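# A short proof of the Teräväinen–Walker theorem on correlations along Beatty sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Teräväinen and Walker on logarithmic two-point correlations of multiplicative functions along Beatty sequences. All three parts follow from one approximate identity, which we prove by an elementary entropy argument. No correlation estimate for multiplicative functions is assumed. The proof of the first part works unchanged for any number of factors, and so proves Frantzikinakis's conjecture on rationally independent Beatty sequences.

## 1. Introduction

Let $\lambda$ be the Liouville function. The *logarithmic mean* of a sequence $g$ is $\lim_{N\to\infty}\frac1{\log N}\sum_{n\le N}g(n)/n$. A multiplicative function $f:\mathbb N\to[-1,1]$ has an ordinary mean value $M(f)$ by Wirsing's theorem, and this is also its logarithmic mean. We put $f(n)=0$ for $n\le0$.

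**Theorem 1.** *Let $\alpha_i>0$ and $\beta_i\in\mathbb R$, and write $A_i(n)=\lfloor\alpha_in+\beta_i\rfloor$.*

1. *If $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\mathbb Q$ and $f_1,\dots,f_k:\mathbb N\to[-1,1]$ are multiplicative, then $\prod_i f_i(A_i(n))$ has logarithmic mean $\prod_iM(f_i)$.*
2. *If $\alpha_1/\alpha_2$ is irrational, then $\lambda(A_1(n))\lambda(A_2(n))$ has logarithmic mean $0$.*
3. *If $\alpha_1/\alpha_2=s_1/s_2$ with $s_1,s_2\in\mathbb N$, then the set $S=\{n\in\mathbb N:s_2A_1(n)=s_1A_2(n)\}$ has a natural density $\delta$, and $\lambda(A_1(n))\lambda(A_2(n))$ has logarithmic mean $\lambda(s_1s_2)\delta$. This mean is $0$ if and only if $S$ is finite.*

### Previous results

With $k=2$, this is the main theorem of Teräväinen and Walker [TW, Theorem 1.2]. Some special cases were known earlier. Part 3 with integer parameters is Tao's logarithmic two-point Chowla theorem [T]. Frantzikinakis [F] treated two shifts of one Beatty sequence with irrational slope greater than $1$. Crnčević, Hernández, Rizk, Sereesuchart and Tao [CHRST] treated $\lambda(n)\lambda(\lfloor\alpha n\rfloor)$.

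Part 1 for all $k$, with $\beta_i=0$, was posed by Frantzikinakis; see [F, Problem 2] and [TW, Conjecture 1.1]. For $k\ge3$, the best result I know bounds the difference between the two sides by $1-\eta$ for some $\eta>0$ [TW, Theorem 1.6(1)].

The proof in [TW] is the only proof of the full two-point theorem that I know. It decomposes Bohr sets, approximates them by trigonometric polynomials, and applies the Kátai–Bourgain–Sarnak–Ziegler criterion. Pretentious functions are handled separately by the Daboussi–Delange theorem. The remaining case is reduced to two deep correlation theorems:

- Tao's two-point Elliott theorem [T], which uses entropy decrement, short-interval estimates and the circle method;
- the Frantzikinakis–Host theorem on twisted correlations [FH], which uses entropy decrement and ergodic structure theory.

### What is new

Our proof uses none of those reductions and neither correlation theorem. We apply entropy decrement once, directly to the Beatty correlation, and prove the required lemma in full. The only deep inputs are the short-interval estimates for a *single* multiplicative function that already underlie [T]. The case $k\ge3$ of part 1, which appears to be new, needs no additional argument.

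The new idea is to replace the residue $n\bmod p$ in the entropy argument by the whole vector
$$(n,\lfloor\alpha_1n\rfloor,\dots,\lfloor\alpha_kn\rfloor)\bmod p .$$
This vector records a position in a cube of side $p$. Although the cube has $p^{k+1}$ points, each $f_i$ sees only one coordinate, so the relevant function values carry only $O(p)$ entropy. For most $p$, the position is therefore nearly independent of those values. This lets us shift the arguments of the $f_i$ *independently*, which turns the correlation into a product of short averages.

Entropy decrement is due to Tao [T]. Generalised limits and the telescoping form of the argument come from Tao and Teräväinen [TT1, TT2]; the case $d=1$ of Proposition 3 is essentially their approximate functional equation. Lemma 4 is a standard spectral version of the last step of [T]. We do not address the other results of [TW], namely Theorems 1.5, 1.6(2) and 1.8 and Corollary 1.7.

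## 2. Notation and quoted results

Write $e(t)=e^{2\pi it}$, and write $\operatorname{Av}$ for the uniform average over a finite set. The range $h\le H$ means $1\le h\le H$. A statement holds for *almost all primes* if the exceptional primes satisfy $\sum1/p<\infty$. Finitely many such statements hold simultaneously for almost all primes, and hence for infinitely many.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For bounded $g$, put
$$\mathbb Eg=\mathbb E_n\,g(n)=\lim_{N\to\mathcal U}\frac1{\log N}\sum_{n\le N}\frac{g(n)}n .$$
Since $\mathcal U$ is arbitrary, it suffices to prove Theorem 1 with $\mathbb E$ in place of the logarithmic mean.

The functional $\mathbb E$ is linear, positive and shift invariant, and it ignores finitely many terms. For real $g$, it lies between the lower and upper ordinary means. Substitution gives $\mathbb E_n\,g(qn+r)=q\,\mathbb E_n\,g(n)1_{n\equiv r\ (q)}$, and hence
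$$\mathbb Eg=\operatorname*{Av}_{0\le r<q}\mathbb E_n\,g(qn+r),\qquad \mathbb Eg=\mathbb E_n\,g(\lfloor n/q\rfloor).\tag{1}$$

If $u(n)=\alpha n+O(1)$ is integer valued and $\alpha>0$, then
$$\mathbb E_n\operatorname*{Av}_{h\le H}g(u(n)+c+h)=\mathbb Eg+O_u\!\left(\frac{\mathbb E|g|}{H}\right)\tag{2}$$
uniformly in $c\in\mathbb Z$. Indeed, by shift invariance we may take $c=0$. Each large $m$ equals $u(n)+h$ for $H/\alpha+O_u(1)$ pairs $(n,h)$, and for these $1/n=\alpha/m+O_{u,H}(m^{-2})$. Changing the cutoff from $\alpha N$ to $N$ does not affect $\mathbb E$. This proves (2). The case $H=1$ gives
$$\mathbb E_n|g(u(n)+c)|\ll_u\mathbb E|g|.\tag{3}$$

We use Weyl's equidistribution theorem, Herglotz's theorem on positive definite sequences, and the Shannon and Pinsker inequalities [CT]. We also quote the following results, in which $f:\mathbb N\to[-1,1]$ is multiplicative.

**(W)** (Wirsing; see [Te, Chapter III.4].) The mean $M(f)$ exists. If $M(f)\neq0$, then $\sum_p(1-f(p))/p<\infty$.

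**(MR)** (Matomäki–Radziwiłł [MR, Theorem 1].)
$$\lim_{H\to\infty}\ \limsup_{N\to\infty}\ \operatorname*{Av}_{n\le N}\Big|\operatorname*{Av}_{h\le H}f(n+h)-M(f)\Big|=0 .$$

**(MRT)** (Matomäki–Radziwiłł–Tao [MRT, Theorem 1.3].) For every rational $\xi$,
$$\lim_{H\to\infty}\ \limsup_{N\to\infty}\ \operatorname*{Av}_{n\le N}\Big|\operatorname*{Av}_{h\le H}\lambda(n+h)e(h\xi)\Big|=0 .$$

**(V)** (Vinogradov; see [IK, Chapters 13 and 21].) For irrational $\xi$, we have $\sum_{p\le P}e(p\xi)=o(\pi(P))$.

In (MR) and (MRT) we may replace $\limsup_N\operatorname{Av}_{n\le N}$ by $\mathbb E_n$.

## 3. The entropy lemma

We regard a finite-valued sequence $Z$ as a random variable, with $\mathbb P(Z=a)=\mathbb E_n1_{Z(n)=a}$. Finitely many such sequences have a joint distribution, which is unchanged by a common shift of $n$. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. Let $D_q=\{0,\dots,q-1\}^d$.

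**Lemma 2.** *Let $v:\mathbb Z\to\mathbb Z^d$ be such that $Y_q(n)=v(n)\bmod q$ is uniformly distributed on $D_q$ for every $q$. Let $x$ be a finite-valued sequence such that $x(n)$ determines $v(n+1)-v(n)$. Put $W_L(n)=(x(n+j))_{-L\le j<L}$. Fix $K\in\mathbb N$ and $\varepsilon>0$. Then, for almost all primes $p$, every function $F$ with $|F|\le1$ satisfies*
$$\Big|\mathbb E\,F(W_{Kp},Y_p)-\operatorname*{Av}_{y\in D_p}\mathbb E\,F(W_{Kp},y)\Big|\le\varepsilon .$$

*Proof.* Put $\eta(L,q)=\mathbf H(W_L\mid Y_q)/L\ge0$. The block $W_{2L}(n)$ consists of the two halves $W_L(n\pm L)$. Each half determines the corresponding difference $v(n\pm L)-v(n)$. So, given that half, $Y_q(n)$ and $Y_q(n\pm L)$ determine each other. By shift invariance,
$$\mathbf H\big(W_L(n\pm L)\mid Y_q(n)\big)=\mathbf H(W_L,Y_q)-\mathbf H(Y_q)=L\,\eta(L,q).$$
Subadditivity of entropy now gives $\eta(2L,q)\le\eta(L,q)$.

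Let $L_p$ be the power of $2$ in $[Kp,2Kp)$. Let $q_p$ be the product of the primes less than $p$, and let $p'$ be the prime after $p$. By the Chinese remainder theorem, $Y_{q_p}$ and $Y_p$ are independent, and together they are equivalent to $Y_{q_{p'}}$. Hence
$$
\begin{aligned}
\mathbf I(W_{Kp};Y_p)&\le\mathbf I(W_{L_p},Y_{q_p};Y_p)=\mathbf I(W_{L_p};Y_p\mid Y_{q_p})\\
&=L_p\big(\eta(L_p,q_p)-\eta(L_p,q_{p'})\big)\\
&\le2Kp\,\big(\eta(L_p,q_p)-\eta(L_{p'},q_{p'})\big).
\end{aligned}
$$
Dividing by $p$ and telescoping gives $\sum_p\mathbf I(W_{Kp};Y_p)/p<\infty$. Thus $\mathbf I(W_{Kp};Y_p)\le\varepsilon^2/2$ for almost all $p$. For these $p$, Pinsker's inequality says that the joint law of $(W_{Kp},Y_p)$ is within $\varepsilon$ in $\ell^1$ of the product of its marginals. ∎

## 4. The main identity

In this section, suppose that
$$\alpha_i=a_i\cdot\omega,\qquad a_i\in\mathbb Z^d,\qquad\omega=(1,\omega_2,\dots,\omega_d),\tag{4}$$
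where the coordinates of $\omega$ are linearly independent over $\mathbb Q$. We allow $d=1$. Let $f_1,\dots,f_k:\mathbb N\to[-1,1]$ be multiplicative, and put
$$C=\mathbb E_n\prod_if_i(A_i(n)).$$

For $t\in\mathbb R^d$, define $B_i(t)=\lfloor a_i\cdot t-\alpha_i\{t_1\}+\beta_i\rfloor$, where $\{\cdot\}$ is the fractional part. Then
$$B_i(\tau\omega)=A_i(\lfloor\tau\rfloor)\quad(\tau\in\mathbb R),\qquad B_i(t+m)=B_i(t)+a_i\cdot m\quad(m\in\mathbb Z^d).\tag{5}$$
On $[0,1)^d$, each $B_i$ is the integer part of an affine function. So finitely many hyperplanes cut this cube into cells on whose interiors all the $B_i$ are constant.

We take integer parts of vectors coordinatewise. For $y\in D_p$ and $z\in\mathbb Z^d$, put
$$u_i(n)=a_i\cdot\lfloor n\omega\rfloor=\alpha_in+O(1),\qquad c_{i,p}(y)=pB_i(y/p)-a_i\cdot y=O(p),$$
$$T_p(z)=\operatorname*{Av}_{y\in D_p}\mathbb E_n\prod_if_i\big(u_i(n)+c_{i,p}(y)+a_i\cdot z\big).$$

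**Proposition 3.** *Fix $z\in\mathbb Z^d$ and $\varepsilon>0$. For almost all primes $p$,*
$$|f_1(p)\cdots f_k(p)\,C-T_p(z)|\le\varepsilon .$$

The first term does not depend on $z$. We may therefore replace $T_p(z)$ by its average over any fixed finite set of $z$.

*Proof.* Let $v(n)=\lfloor n\omega\rfloor+z$ and $Y_q(n)=v(n)\bmod q$. On each residue class of $n$ modulo $q$, the vector $(n\omega_2/q,\dots,n\omega_d/q)$ is equidistributed modulo $1$ by Weyl's theorem. Hence $Y_q$ is uniformly distributed on $D_q$.

*Step 1: multiply by $p$.* We have $f_i(pm)=f_i(p)f_i(m)$ unless $p\mid m$, and $\mathbb E_n1_{p\mid A_i(n)}\ll1/p$ by (3). Using (1), we get
$$f_1(p)\cdots f_k(p)\,C=\mathbb E_n\prod_if_i\big(pA_i(\lfloor n/p\rfloor)\big)+O(1/p).$$

*Step 2: express the arguments through $Y_p$.* Write $v(n)=pm+y$ with $y=Y_p(n)$. Then $n\omega/p=m+y/p+O_z(1/p)$. Only a proportion $O_z(1/p)$ of the points $y/p$ lie within $O_z(1/p)$ of a cell boundary. So, outside a set of $n$ of density $O_z(1/p)$, (5) gives
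$$pA_i(\lfloor n/p\rfloor)=pB_i(n\omega/p)=p\,a_i\cdot m+pB_i(y/p)=a_i\cdot v(n)+c_{i,p}(y).\tag{6}$$
With $G_p(n,y)=\prod_if_i(a_i\cdot v(n)+c_{i,p}(y))$, we now have
$$f_1(p)\cdots f_k(p)\,C=\mathbb E_n\,G_p(n,Y_p(n))+O_z(1/p),\qquad T_p(z)=\operatorname*{Av}_{y\in D_p}\mathbb E_n\,G_p(n,y).$$

*Step 3: apply Lemma 2.* Multiplicativity is no longer needed. Round the values of each $f_i$ towards zero to multiples of $\varepsilon$. This changes $G_p$ by at most $k\varepsilon$.

Let $R$ bound all the numbers $|a_i\cdot(v(n+1)-v(n))|$. Let $x(n)$ list $v(n+1)-v(n)$ together with the rounded values $f_i(a_i\cdot v(n)+j)$ for $i\le k$ and $|j|\le R$. This sequence is finite valued.

The block $W_L(n)$ determines the integers
$$a_i\cdot(v(n+l)-v(n))=\alpha_il+O(1),\qquad -L\le l<L,$$
and consecutive ones differ by at most $R$. It therefore determines the rounded value $f_i(a_i\cdot v(n)+j)$ for every $|j|\le\alpha_iL-O(1)$. Since $c_{i,p}(y)=O(p)$, there is a $K$ independent of $p$ such that the rounded $G_p(n,y)$ has the form $F_p(W_{Kp}(n),y)$ with $|F_p|\le1$.

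By Lemma 2, the difference in the proposition is at most $(2k+1)\varepsilon+O_z(1/p)$ for almost all $p$. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

## 5. Proof of Theorem 1

### Part 1

Take $\omega=(1,\alpha_1,\dots,\alpha_k)$, so that the $a_i$ are the last $k$ coordinate vectors. Put $M=\prod_iM(f_i)$. The average of $T_p(0,h_1,\dots,h_k)$ over $h_1,\dots,h_k\le H$ is
$$\operatorname*{Av}_{y\in D_p}\mathbb E_n\prod_i\ \operatorname*{Av}_{h\le H}f_i\big(u_i(n)+c_{i,p}(y)+h\big).$$
By (3), this differs from $M$ by
$$\ll\sum_i\mathbb E_m\Big|\operatorname*{Av}_{h\le H}f_i(m+h)-M(f_i)\Big|,$$
uniformly in $p$. This bound tends to $0$ as $H\to\infty$, by (MR). Fixing a large $H$ and applying Proposition 3, we find that for every $\varepsilon>0$,
$$|f_1(p)\cdots f_k(p)\,C-M|\le\varepsilon\quad\text{for almost all }p.\tag{7}$$

If $M\ne0$, then (W) shows that every $f_i(p)\ge1-\varepsilon$ for almost all $p$. So (7) gives $C=M$.

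Suppose that $M=0$ but $C\neq0$. By (3), every $M(|f_i|)$ is nonzero. By (W), every $|f_i(p)|\ge1/2$ for almost all $p$. This contradicts (7) when $\varepsilon<2^{-k}|C|$. Hence $C=M$ in this case too. ∎

### Part 2

From now on, $k=2$ and $f_1=f_2=\lambda$, so $f_1(p)f_2(p)=1$.

By (1), we may treat each residue class of $n$ modulo a fixed $Q$ separately. This replaces $(\alpha_i,\beta_i)$ by $(Q\alpha_i,\alpha_ir+\beta_i)$. Choose a basis $1,\omega_2,\dots,\omega_d$ of the rational span of $1,\alpha_1,\alpha_2$, and choose $Q$ to clear denominators. We may then assume (4).

Since $\alpha_1/\alpha_2$ is irrational, $a_1$ and $a_2$ are not proportional. Choose $w\in\mathbb Z^d$ with $a_2\cdot w=0$ and $q:=a_1\cdot w>0$. The shift $z=hw$ moves only the first factor of $T_p(z)$. So (3) gives, uniformly in $p$,
$$\Big|\operatorname*{Av}_{h\le H}T_p(hw)\Big|\ll\mathbb E_m\Big|\operatorname*{Av}_{h\le H}\lambda(m+qh)\Big|\le\sum_{j=0}^{q-1}\mathbb E_m\Big|\operatorname*{Av}_{h\le qH}\lambda(m+h)e(jh/q)\Big|.$$
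The right side tends to $0$ as $H\to\infty$, by (MRT). Proposition 3 gives $C=0$. ∎

### Part 3

This part contains Tao's theorem for $\lambda$, and it needs one more lemma. For $b\in\mathbb Z^2$, put
$$\rho_b(p)=\mathbb E_m\,\lambda(s_1m+pb_1)\lambda(s_2m+pb_2).$$
Let $\operatorname{Av}^*_{p\le P}$ be the average over primes $p\le P$ with weights proportional to $1/p$.

**Lemma 4.** *If $s_2b_1=s_1b_2$, then $\rho_b(p)=\lambda(s_1s_2)$ for all $p$. Otherwise $\operatorname{Av}^*_{p\le P}\rho_b(p)\to0$ as $P\to\infty$.*

*Proof.* Put $s=s_1s_2$ and $\Delta=s_1b_2-s_2b_1$. Multiply the two arguments of $\lambda$ by $s_2$ and $s_1$ respectively, and substitute $n=sm+ps_2b_1$. This gives
$$\lambda(s)\rho_b(p)=\mathbb E_n\,\lambda(n)\lambda(n+p\Delta)\cdot s1_{n\equiv ps_2b_1\ (s)}.\tag{8}$$
If $\Delta=0$, the right side is $1$. Assume $\Delta\ne0$.

The sequence $h\mapsto\mathbb E_n\lambda(n)\lambda(n+h)$ is positive definite. By Herglotz's theorem, there is a probability measure $\sigma$ on $\mathbb R/\mathbb Z$ such that
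$$\mathbb E_n\Big|\sum_h\gamma_h\lambda(n+h)\Big|^2=\int\Big|\sum_h\gamma_he(h\xi)\Big|^2d\sigma(\xi)\tag{9}$$
for all finitely supported $(\gamma_h)$. For rational $\xi_0$, take $\gamma_h=e(-h\xi_0)/H$ for $1\le h\le H$, and $\gamma_h=0$ otherwise. The right side of (9) is at least $\sigma(\{\xi_0\})$, while the left side tends to $0$ by (MRT). Thus $\sigma(\mathbb Q/\mathbb Z)=0$.

In (8), expand
$$s1_{n\equiv ps_2b_1\ (s)}=\sum_{j=0}^{s-1}e(-jn/s)\,e(jpb_1/s_1).$$
Average over $p$, apply Cauchy–Schwarz in $n$, and use (9). We obtain
$$\big|\operatorname{Av}^*_{p\le P}\rho_b(p)\big|\le\sum_{j=0}^{s-1}\left(\int\big|\operatorname{Av}^*_{p\le P}\,e\big(p(\Delta\xi+jb_1/s_1)\big)\big|^2\,d\sigma(\xi)\right)^{1/2}.$$
By (V) and partial summation, each integrand tends to $0$ at every irrational $\xi$. Dominated convergence completes the proof. ∎

Now write $\alpha_i=s_i\theta$. Then $S=\{n:\psi(\theta n)=0\}$, where
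$$\psi(t)=s_2\lfloor s_1t+\beta_1\rfloor-s_1\lfloor s_2t+\beta_2\rfloor$$
is a right-continuous step function of period $1$. Its zero set in $[0,1)$ is a finite union of half-open intervals. If $\theta$ is rational, $S$ is periodic. If $\theta$ is irrational, Weyl's theorem applies. In both cases $S$ has a density $\delta$, which is positive unless $S$ is empty. So $\delta=0$ exactly when $S$ is finite.

It remains to prove $C=\lambda(s_1s_2)\,\mathbb E1_S$. By (1), this identity can be checked separately on residue classes. If $\theta$ is rational, we may therefore assume it is an integer. We then absorb it into $s_1$ and $s_2$, which changes neither $S$ nor $\lambda(s_1s_2)$.

Thus $\theta=1$ or $\theta$ is irrational. Take $\omega=(1)$ or $\omega=(1,\theta)$ accordingly. Then (4) holds with $a_i=s_iw$, where $w$ is the last coordinate vector. The arguments of $\lambda$ in $T_p(hw)$ are
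$$s_i\big(\lfloor\theta n\rfloor-y_d+h\big)+pB_i(y/p).$$

The map $B=(B_1,B_2)$ takes finitely many values $b$ on $[0,1)^d$. Let $\mu_b$ be the volume of the set where $B=b$. By (2), and by counting the points $y/p$ in each cell,
$$\operatorname*{Av}_{h\le H}T_p(hw)=\operatorname*{Av}_{y\in D_p}\rho_{B(y/p)}(p)+O(1/H)=\sum_b\mu_b\,\rho_b(p)+O(1/H+1/p).$$
By Proposition 3, for every $\varepsilon>0$ we have $|C-\sum_b\mu_b\rho_b(p)|\le\varepsilon$ for almost all $p$. Apply $\operatorname{Av}^*_{p\le P}$ and let $P\to\infty$, so that the weight of the exceptional primes tends to $0$. Since $\varepsilon$ is arbitrary, Lemma 4 gives
$$C=\lambda(s_1s_2)\sum_{b:\ s_2b_1=s_1b_2}\mu_b .$$

Finally, use (6) with $z=0$. Outside a set of $n$ of density $O(1/p)$, we have $\lfloor n/p\rfloor\in S$ if and only if $b=B(Y_p(n)/p)$ satisfies $s_2b_1=s_1b_2$. Taking means, using (1) and letting $p\to\infty$, we see that the last sum equals $\mathbb E1_S$. ∎
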